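\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prBPP}{\mathsf{prBPP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\GapVol}{\mathrm{GapVol}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\poly}{poly}

\begin{document}

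\title{Deterministically approximating the volume of a convex hull is as hard as derandomization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a polytope can be approximated in randomized polynomial time. Whether the randomness can be removed for explicitly given polytopes is a long-standing question. We show that for polytopes given by their vertices this is, up to quasi-polynomial time, the general problem of derandomization. For every fixed $\delta\in(0,1)$, approximating the volume of the convex hull of given points in $\R^d$ within a factor $\exp(d^{1-\delta})$ is complete for promise-$\mathsf{BPP}$ under deterministic quasi-polynomial-time reductions. The hard instances are centrally symmetric, lie between the cross-polytope and its dilate by $1.01$, and have vertices with at most six nonzero coordinates. A deterministic polynomial-time algorithm with this guarantee would put identity testing of symbolic determinants in $\mathsf{P}$. One with the far weaker guarantee $\exp(d/2^{(\log\log d)^2})$ would already prove $\NEXP\not\subseteq\Ppoly$. The proof perturbs the cross-polytope so that each facet moves by an amount that reflects the outcome of an interactive proof.
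\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polytope can be given explicitly in two standard ways: by a list of inequalities, or as the convex hull of a list of points. In both cases the volume is \#P-hard to compute exactly~\cite{DF88,Kha89}. In both cases the algorithm of Dyer, Frieze and Kannan~\cite{DFK91} approximates it within a factor $1+\eps$ in randomized polynomial time.

Volume estimation is a standard example of the power of randomness~\cite{DF91,RV08}. A deterministic algorithm that sees a convex body in $\R^d$ only through polynomially many membership queries must err by a factor $d^{\Omega(d)}$~\cite{Ele86,BF87}, and a factor $d^{O(d)}$ is achievable~\cite{GLS88}. But this lower bound exploits the algorithm's ignorance of the body. An algorithm that is handed the whole polytope escapes it.

For explicit polytopes, better deterministic algorithms have been found class by class. A recent example, and the starting point of this paper, is the work of Narayanan and Srivastava~\cite{NS25}. For Kostka polytopes with polynomially bounded integer data they obtain a factor $\exp(O(\sqrt d\log d))$, and they stress that no subexponential factor is known for general polytopes. This raises a basic question. Is the derandomization of volume a problem about convex geometry, which might yield to a good geometric idea, or does it contain the derandomization of every algorithm?

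\subsection{Our contribution}
We answer this question for polytopes given as convex hulls: it contains the derandomization of every algorithm, with quasi-polynomial overhead. We write $\prBPP$ for the class of promise problems solvable in randomized polynomial time with bounded error.

\medskip
\paragraph{\textbf{Main result.}}
Our main result, Theorem~\ref{thm:main}, turns a Boolean circuit into a list of points. The volume of their convex hull is large if the circuit accepts most inputs, and far smaller if it rejects most inputs. For a circuit of size $s$ the reduction takes time $s^{O(\log s/\log\log s)}$, and it takes polynomial time when the depth is polylogarithmic. For each fixed $\delta\in(0,1)$ this has the following consequences.
\begin{enumerate}
\item Approximating the volume of a convex hull within $\exp(d^{1-\delta})$ is $\prBPP$-complete under quasi-polynomial-time reductions. It can be done in deterministic quasi-polynomial time \emph{if and only if} every problem in $\prBPP$ can (Corollary~\ref{cor:complete}).
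\item If it can be done in deterministic polynomial time, then every randomized polynomial-size circuit of polylogarithmic depth can be simulated in deterministic polynomial time. In particular, Edmonds' problem of testing whether a symbolic determinant vanishes identically is then in $\mathsf{P}$ (Corollary~\ref{cor:poly}).
\item A deterministic quasi-polynomial-time algorithm with factor $\exp(d/2^{(\log\log d)^2})$ implies $\NEXP\not\subseteq\Ppoly$ (Corollary~\ref{cor:lower}).
\end{enumerate}
Thus a guarantee of the quality obtained in~\cite{NS25} cannot be extended to all convex hulls without proving a superpolynomial lower bound for general Boolean circuits.

\begin{remark}
These results do not suggest that a deterministic approximation scheme fails to exist. Under the hardness assumption of Impagliazzo and Wigderson~\cite{IW97} it does exist. They identify what must be proved in order to exhibit one.
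\end{remark}

\begin{remark}
Our polytopes satisfy $P=-P$ and $B_d\subseteq P\subseteq 1.01\,B_d$, where $B_d$ is the cross-polytope. So the hardness does not come from poor conditioning or from the difficulty of rounding a body. Nor does it come from a succinct encoding, since every vertex is listed.
\end{remark}

\subsection{Related work}
Perturbing a cross-polytope so that the volume sums over its $2^d$ facets is an idea from the \#P-hardness proofs of Dyer and Frieze~\cite{DF88} and Khachiyan~\cite{Kha89}, where a single point is added. Such instances are easy to approximate: Ando and Kijima~\cite{AK20} gave a deterministic fully polynomial approximation scheme for the hull of a cross-polytope and one further point. Our theorem shows what happens when many points are added. Other deterministic algorithms for special classes include those of Barvinok and Rudelson~\cite{BR24}, Barvinok~\cite{Bar26} and Gunluk~\cite{Gun26}. We know of no earlier result relating the deterministic approximation of the volume of an explicit polytope to general derandomization.

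Impagliazzo, Kabanets and Wigderson~\cite{IKW02} proved that derandomizing $\prBPP$ implies circuit lower bounds, and we use their theorem. Kabanets and Impagliazzo~\cite{KI04} showed that derandomizing one natural problem, polynomial identity testing, implies a Boolean or an arithmetic lower bound; see~\cite{CGGM26} for recent work in that direction. For volume, the conclusion is the Boolean lower bound outright.

The first step of our reduction is not new. Fortnow and Lund~\cite{FL93} showed that public-coin verifiers need only logarithmic space for $\mathsf{NC}$, and space $O(\log^2n/\log\log n)$ for $\mathsf{P}$; see~\cite{Con93} for the model. Proposition~\ref{prop:game} is a version of their theorem for an individual circuit. We prove it with the protocol of Goldwasser, Kalai and Rothblum~\cite{GKR15}, which rests on sum-check~\cite{LFKN92}, and we merge claims by a random linear combination as in~\cite{CFS17}. Writing the value of a game against chance as a linear program is classical~\cite{Man60}. Closest in spirit is the work of Kalai, Raz and Regev~\cite{KRR16}, who used proof systems and a quasi-polynomial reduction to show that approximate optimization over a fixed polytope is $\mathsf{P}$-hard. What we add is the passage from the \emph{average} value of such a program to the volume of a convex hull.

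\subsection{Technical overview and organization}
Section~\ref{sec:prelim} fixes notation and quotes the two theorems that we need. The argument then has three parts.

\medskip
\paragraph{\textbf{Encoding the circuit.}}
An approximate volume cannot detect exponentially small features of a well-rounded body. So the usual simulation of a circuit by a linear program, in which errors may double at each gate, is useless here. Maxima and averages do not amplify errors, and an interactive proof is a computation that uses only these two operations. In Section~\ref{sec:circuit} we convert a circuit into such a game. We then convert the game into a covering program whose optimum is stable under perturbation.

\medskip
\paragraph{\textbf{Encoding the program.}}
The volume of $P$ is an integral of a function of its norm, and the norm of a point is the optimum of a linear program over the polar of $P$. In Section~\ref{sec:polytope} we make this the covering program. The signs of a few coordinates of the point of integration supply a uniformly random input to the circuit.

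The obstacle is that the remaining coordinates, which supply the objective function, are just as random. A convex hull offers no way to hold a coordinate fixed. We therefore make many copies of each variable and impose each constraint on \emph{every} choice of copies. All copies then take the same value at an optimum, so the program sees only the sum of their random costs. This sum is concentrated around a value of our choosing.

\medskip
\paragraph{\textbf{Amplifying the gap.}}
The construction changes the volume by an inverse polynomial amount. In Section~\ref{sec:main} we amplify this with free sums and derive the consequences.

\subsection{Discussion}
Three questions remain. First, our reduction produces vertices. It says nothing about polytopes given by inequalities, which is the model considered in~\cite{NS25}. Second, it does not reach approximation factors of the form $(1+\eps)^d$.

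Third, for circuits of unrestricted depth the reduction is quasi-polynomial and not polynomial. The loss occurs only in Proposition~\ref{prop:game}, so games of polynomial size would give completeness under polynomial-time reductions. A protocol for $\mathsf{P}$ with a logarithmic-space verifier is stated in~\cite{GKR15}. Its messages can be polynomially long, however, while a node of our game has to store a whole message until the next coin is tossed. We do not see how to obtain small games from it.

\section{Definitions and Preliminaries}\label{sec:prelim}
Logarithms are to base two. \emph{Quasi-polynomial} time means time $2^{(\log \ell)^{O(1)}}$ on inputs of length $\ell$. A number $\widehat V$ approximates $V$ \emph{within a factor} $\alpha\ge1$ if $V/\alpha\le\widehat V\le\alpha V$.

\subsection{Norms and volumes}
Let $B_d$ be the convex hull of $\pm e_1,\dots,\pm e_d$. Its volume is $2^d/d!$. Let $P\subseteq\R^d$ be the convex hull of a finite set $\mathcal P=-\mathcal P$ that spans $\R^d$. Then $P$ is the unit ball of the norm
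\begin{equation}\label{eq:polar}
\|y\|_P=\max\{y\cdot z: z\in P^\circ\},\qquad P^\circ=\{z: p\cdot z\le1\text{ for all }p\in\mathcal P\}.
\end{equation}
We put $\nu(P)=\vol(P)/\vol(B_d)$. The \emph{free sum} $P^{\oplus k}\subseteq(\R^d)^k$ is the convex hull of $k$ copies of $\mathcal P$, one in each factor. The next lemma is standard and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:gauge}
Let $Y\in\R^d$ have independent coordinates with density $\frac12e^{-|y|}$. Then
\[
\nu(P)=\E\exp\bigl(\|Y\|_1-\|Y\|_P\bigr)\qquad\text{and}\qquad \nu(P^{\oplus k})=\nu(P)^k .
\]
\end{lemma}

\begin{definition}[\textbf{The gap problem}]
Fix $\delta\in(0,1)$. An instance of $\GapVol_\delta$ is a list of points in $\Q^d$, with convex hull $P$, and a rational $V>0$. It is a yes-instance if $\vol(P)\ge\exp(d^{1-\delta})V$, and a no-instance if $\vol(P)\le\exp(-d^{1-\delta})V$.
\end{definition}

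\begin{theorem}[\cite{DFK91}]\label{thm:dfk}
Given a list of points in $\Q^d$ and $\eps>0$, a randomized algorithm approximates the volume of their convex hull within a factor $1+\eps$, with probability at least $3/4$, in time polynomial in the input length and $1/\eps$.
\end{theorem}

The theorem in~\cite{DFK91} concerns bodies with a membership oracle and known inner and outer balls. For a full-dimensional hull, linear programming supplies the oracle, and any full-dimensional simplex on the given points supplies the inner ball.

\subsection{Circuits and derandomization}
A \emph{circuit} $C$ has inputs $x_1,\dots,x_n$, with $n\ge1$, and NAND gates of fan-in two. Its \emph{size} $s$ counts inputs and gates, and its depth is denoted by $\Delta\ge1$. By adding unused gates we assume $s\ge16$. We write $\acc(C)$ for the fraction of $x\in\{0,1\}^n$ with $C(x)=1$.

The \emph{circuit acceptance problem} is to distinguish $\acc(C)\ge2/3$ from $\acc(C)\le1/3$. It is $\prBPP$-complete under polynomial-time many-one reductions, because a randomized algorithm on a fixed input is a circuit in its random bits.

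\begin{theorem}[\cite{IKW02}]\label{thm:ikw}
If $\NEXP\subseteq\Ppoly$, then $\NEXP=\mathsf{MA}$.
\end{theorem}

\subsection{Games}
\begin{definition}[\textbf{Games and their values}]
A \emph{game} $\Gamma$ on $n$ inputs is a finite directed acyclic graph with a root $o$. On input $x\in\{0,1\}^n$, each node $v$ has a value $\val_v(x)\in[0,1]$ determined by its type.
\begin{itemize}
\item An \emph{accepting sink} has value $1$, and a \emph{rejecting sink} has value $0$.
\item A \emph{prover node} has at least one successor, and takes the maximum of their values.
\item A \emph{coin node} has two successors, possibly equal, and takes the average of their values.
\item A \emph{query node} has an index $i$ and successors $v_0,v_1$, and takes the value of $v_{x_i}$.
\end{itemize}
The value of the game is $\val_\Gamma(x)=\val_o(x)$.
\end{definition}

To treat the last three types together, we assign to each non-sink a set of \emph{moves} $(v',v'',\psi)$. Here $v',v''$ are successors and $\psi$ is one of the functions $1$, $x_i$, $1-x_i$. A prover node has the move $(v',v',1)$ for each successor $v'$. A coin node with successors $v',v''$ has the move $(v',v'',1)$. A query node has the moves $(v_1,v_1,x_i)$ and $(v_0,v_0,1-x_i)$. Since all values lie in $[0,1]$, in every case
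\begin{equation}\label{eq:bellman}
\val_v(x)=\max_{(v',v'',\psi)}\Bigl(\frac{\val_{v'}(x)+\val_{v''}(x)}2+\psi(x)-1\Bigr).
\end{equation}

\section{Encoding the circuit: Games and covering programs}\label{sec:circuit}
This section represents the output of a circuit by the optimum of a linear program. The properties needed later are Proposition~\ref{prop:game} and Lemmas~\ref{lem:value} and~\ref{lem:stable}.

\subsection{From a circuit to a game}
\begin{proposition}\label{prop:game}
Given a circuit $C$ of size $s$ and depth $\Delta$, one can construct a game $\Gamma$ with $N$ nodes, in time $\poly(N)$, such that
\[
s\le N\le(\Delta\log s)^{O(\log s/\log\log s)}
\]
and such that $\val_\Gamma(x)=1$ if $C(x)=1$, while $\val_\Gamma(x)\le1/10$ if $C(x)=0$.
\end{proposition}

\begin{proof}
\emph{Arithmetization.} Number the inputs $1,\dots,n$ and the gates $n+1,\dots,s$, and let $g_*$ be the output gate. For a gate $g$, let $g',g''$ be its predecessors and put $\theta_g=1$. For an input $g$, put $g'=g''=g$ and $\theta_g=0$. Define vectors $X^0,\dots,X^\Delta\in\F_2^s$ by
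\[
X^0=(x_1,\dots,x_n,0,\dots,0),\qquad X^t_g=\theta_g+X^{t-1}_{g'}X^{t-1}_{g''}.
\]
Then $X_g^t$ is the value of $g$ once $t$ is at least the depth of $g$. In particular $X^\Delta_{g_*}=C(x)$.

Let $h=\lceil\sqrt{\log s}\,\rceil$, and let $m$ be the least integer with $h^m\ge s$. Let $q$ be the least power of two with $q\ge20h\Delta(2m+1)$, and let $\F$ be the field with $q$ elements. Fix $H\subseteq\F$ of size $h$, and identify $\{1,\dots,s\}$ with a subset of $H^m$. Let $\chi_g$ be the polynomial on $\F^m$, of degree less than $h$ in each variable, which is $1$ at $g$ and $0$ on the rest of $H^m$. Put $f_t=\sum_{g=1}^sX^t_g\chi_g$.

A \emph{label} is a triple $\lambda=(y,y',\alpha)\in\F^m\times\F^m\times\F$. We also regard it as the vector in $\F^s$ with entries $\lambda_g=\chi_g(y)+\alpha\chi_g(y')$, so that
\begin{equation}\label{eq:label}
\lambda\cdot X^t=f_t(y)+\alpha f_t(y').
\end{equation}
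For a label $\lambda$ and $1\le t\le\Delta$, define polynomials in $(z',z'')\in\F^m\times\F^m$ by
\[
w_\lambda(z',z'')=\sum_{g=1}^s\lambda_g\,\chi_{g'}(z')\chi_{g''}(z''),\qquad
F_{t,\lambda}(z',z'')=w_\lambda(z',z'')f_{t-1}(z')f_{t-1}(z'').
\]
The polynomial $F_{t,\lambda}$ has degree less than $2h$ in each variable. For $z\in\F^j$ with $0\le j\le2m$, let $\Sigma_{t,\lambda}(z)$ be the sum of $F_{t,\lambda}$ over $\{z\}\times H^{2m-j}$. The recurrence for $X^t$ gives
\begin{equation}\label{eq:layer}
\lambda\cdot X^t=\lambda\cdot\theta+\Sigma_{t,\lambda}(\emptyset).
\end{equation}

\emph{The game.} There is a prover node for each of the following \emph{claims}, where $c\in\F$:
\begin{align*}
[t,\lambda,c]&:\quad\text{``}\lambda\cdot X^t=c\text{''}&&(0\le t\le\Delta),\\
[t,\lambda,z,c]&:\quad\text{``}\Sigma_{t,\lambda}(z)=c\text{''}&&(1\le t\le\Delta,\ z\in\F^j,\ 0\le j\le2m).
\end{align*}
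The truth of a claim depends on $x$. The root is $[\Delta,(g_*,g_*,0),1]$, which is true exactly when $C(x)=1$. A \emph{draw} is a complete binary tree of $q-1$ new coin nodes whose $q$ outgoing edges are indexed by $\F$. The successors of the claims are as follows.
\begin{enumerate}
\item For $t\ge1$, the only successor of $[t,\lambda,c]$ is $[t,\lambda,\emptyset,c-\lambda\cdot\theta]$.
\item Let $z$ have length less than $2m$. The successors of $[t,\lambda,z,c]$ are a rejecting sink and one draw for each univariate polynomial $p$ over $\F$ of degree less than $2h$ with $\sum_{\alpha\in H}p(\alpha)=c$. Outcome $\alpha$ of this draw leads to $[t,\lambda,(z,\alpha),p(\alpha)]$.
\item Let $z=(z',z'')\in\F^m\times\F^m$. The successors of $[t,\lambda,z,c]$ are a rejecting sink and one draw for each pair $(\beta',\beta'')\in\F^2$ with $w_\lambda(z',z'')\beta'\beta''=c$. Outcome $\alpha$ of this draw leads to $[t-1,(z',z'',\alpha),\beta'+\alpha\beta'']$.
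\item The claim $[0,\lambda,c]$ leads to a network of at most $nq$ query nodes. It reads $x_1,\dots,x_n$ in order and stores the partial sum of $\sum_i\lambda_ix_i$. It ends in an accepting sink if the total is $c$, and in a rejecting sink otherwise.
\end{enumerate}
The graph is acyclic and does not depend on $x$. Every path meets at most $\Delta(2m+1)$ draws.

\emph{True claims have value $1$.} We use induction from the sinks. Case (4) is clear, and case (1) follows from \eqref{eq:layer}. In case (2) choose the polynomial $p_*(\alpha)=\Sigma_{t,\lambda}(z,\alpha)$. In case (3) choose the pair $(f_{t-1}(z'),f_{t-1}(z''))$ and use \eqref{eq:label}. In both cases the draw is available and all its outcomes are true claims.

\emph{False claims have small value.} We show by the same induction that a false claim has value at most $2hj/q$ if every path from it meets at most $j$ draws. In case (4) the value is $0$, and in case (1) the successor is false. In case (2) every available $p$ differs from $p_*$, since their sums over $H$ differ. Hence fewer than $2h$ outcomes of the draw are true claims. In case (3) every available pair differs from $(f_{t-1}(z'),f_{t-1}(z''))$. By \eqref{eq:label}, at most one outcome is then a true claim. In both cases the value is at most $2h/q+2h(j-1)/q$. So a false root has value at most $2h\Delta(2m+1)/q\le1/10$.

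\emph{Size.} There are $q^{O(m)}$ claims, and each contributes at most $q^{2h+1}+nq+3$ nodes. Also $n\le s\le h^m\le q^m$. Thus $s\le N\le q^{O(m+h)}$. Finally $q=(\Delta\log s)^{O(1)}$ and $m+h=O(\log s/\log\log s)$. The field and all successors can be found by enumeration in time $\poly(N)$.
\end{proof}

\subsection{From a game to a covering program}
Fix a game $\Gamma$ on $n$ inputs with $N$ nodes. To obtain a centrally symmetric polytope later, we encode the input by $n+1$ signs. A vector $\sigma=(\sigma_0,\dots,\sigma_n)\in\{\pm1\}^{n+1}$ represents the input $x(\sigma)$ with $x_i=|\sigma_0+\sigma_i|/2$. If $\sigma$ is uniform, so is $x(\sigma)$. For $\zeta\in[-1,1]^{n+1}$ put
\[
\widetilde\psi(\zeta)=1,\quad\frac{|\zeta_0+\zeta_i|}2,\quad\frac{|\zeta_0-\zeta_i|}2
\qquad\text{when}\qquad\psi=1,\quad x_i,\quad1-x_i,
\]
respectively. Then $\widetilde\psi(\sigma)=\psi(x(\sigma))$.

\begin{definition}[\textbf{The covering program}]
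Let $U$ contain two symbols $v$ and $\bar v$ for each node $v$. For $\tau\in\R_{\ge0}^U$ and $\zeta\in[-1,1]^{n+1}$, let $\opt(\tau,\zeta)$ be the minimum of $\tau\cdot u$ over all $u\in\R_{\ge0}^U$ such that
\begin{align}
(u_v+u_{\bar v})/2&\ge1/2&&\text{for each node }v,\label{eq:c1}\\
u_v&\ge1&&\text{for each accepting sink }v,\label{eq:c2}\\
(2u_v+u_{\overline{v'}}+u_{\overline{v''}})/4&\ge\widetilde\psi(\zeta)/2&&\text{for each move }(v',v'',\psi)\text{ at }v.\label{eq:c3}
\end{align}
The \emph{intended cost vector} $b\in\R^U$ has $b_o=2$, and $b_r=1$ for every other $r\in U$.
\end{definition}

Split each constraint containing an absolute value into two linear ones. Every constraint then has the form
\begin{equation}\label{eq:form}
\tfrac14(u_{r_1}+u_{r_2}+u_{r_3}+u_{r_4})\ge c+a\cdot\zeta,
\end{equation}
where the $r_j\in U$ need not be distinct. Either $a=0$ and $c\in\{1/2,1\}$, or $c=0$ and $a=(\pm e_0\pm e_i)/4$. In particular the right side is at most $1$. The list of constraints is invariant under $a\mapsto-a$.

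\begin{lemma}\label{lem:value}
For every $\sigma\in\{\pm1\}^{n+1}$ we have $\opt(b,\sigma)=N+\val_\Gamma(x(\sigma))$.
\end{lemma}

\begin{proof}
We suppress the input $x(\sigma)$. By \eqref{eq:bellman}, the choice $u_v=\val_v$, $u_{\bar v}=1-\val_v$ is feasible. Its cost is $N+\val_o$.

Conversely, let $u$ be feasible, and put $\gamma_v=u_v+u_{\bar v}-1$. By \eqref{eq:c1}, $\gamma_v\ge0$. Let $D(v)$ be the set of proper descendants of $v$. We claim that
\begin{equation}\label{eq:induct}
u_v\ge\val_v-\sum_{w\in D(v)}\gamma_w .
\end{equation}
At sinks this follows from $u\ge0$ and \eqref{eq:c2}. At any other node, take a move attaining the maximum in \eqref{eq:bellman}. By \eqref{eq:c3} and induction,
\[
u_v\ge\psi-1+\frac{(u_{v'}-\gamma_{v'})+(u_{v''}-\gamma_{v''})}2
\ge\psi-1+\frac{\val_{v'}+\val_{v''}}2-\sum_{w\in D(v)}\gamma_w .
\]
Here we used that $\{v'\}$ and $D(v')$ are disjoint subsets of $D(v)$, and likewise for $v''$. This proves \eqref{eq:induct}. Hence $b\cdot u=N+\sum_w\gamma_w+u_o\ge N+\val_o$.
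\end{proof}

\begin{lemma}\label{lem:stable}
Let $\tau,\tau'\in\R_{\ge0}^U$ and $\zeta,\zeta'\in[-1,1]^{n+1}$. Then:
\begin{enumerate}
\item $0\le\opt(\tau,\zeta)\le\|\tau\|_1$, and the optimum is attained at some $u\in[0,4]^U$;
\item $|\opt(\tau,\zeta)-\opt(\tau',\zeta)|\le4\|\tau-\tau'\|_1$;
\item $|\opt(\tau,\zeta)-\opt(\tau,\zeta')|\le\|\tau\|_1\|\zeta-\zeta'\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{eq:form} is at most $1$. So the all-ones vector is feasible, and replacing each $u_r$ by $\min(u_r,4)$ preserves feasibility. This gives (1). For (2), evaluate each objective at an optimizer in $[0,4]^U$ of the other. For (3), note that $\|a\|_1\le1$. Adding $\|\zeta-\zeta'\|_\infty$ to every coordinate therefore turns a feasible vector for $\zeta$ into one for $\zeta'$, and vice versa.
\end{proof}

\section{Encoding the program: A perturbed cross-polytope}\label{sec:polytope}
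In this section we build a polytope whose volume gives the average value of the game $\Gamma$ (Proposition~\ref{prop:volume}). The construction takes time polynomial in $N$ and $n$. Put
\begin{equation}\label{eq:params}
W=\|b\|_1=2N+1,\qquad L=(400W)^2,\qquad\kappa=\frac1{200(n+2)W^2},\qquad\eps=\frac\kappa L .
\end{equation}
For each $r\in U$, let $I_r$ be a set of $Lb_r$ \emph{copies} of $r$. Let $I$ be the disjoint union of these sets, and put $M=|I|=LW$. We work in $\R^{n+1}\times\R^I$, which has dimension $d_0=n+1+M$.

\begin{definition}[\textbf{The polytope of a game}]
The polytope $P_\Gamma$ is the convex hull of the vertices of $B_{d_0}$ and the points
\begin{equation}\label{eq:points}
\frac1{1-\eps c}\Bigl(\eps a,\ \frac{\pm e_{\iota_1}\pm e_{\iota_2}\pm e_{\iota_3}\pm e_{\iota_4}}4\Bigr).
\end{equation}
There is one such point for each constraint \eqref{eq:form}, each choice of copies $\iota_j\in I_{r_j}$ for $1\le j\le4$, and each choice of the four signs.
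\end{definition}

The list has $O(n+N^2L^4)$ points and is invariant under negation. Each point has at most six nonzero coordinates and $\ell_1$-norm at most $(1+\eps/2)/(1-\eps)$. Hence
\begin{equation}\label{eq:sandwich}
B_{d_0}\subseteq P_\Gamma\subseteq1.01\,B_{d_0}.
\end{equation}

For $(\xi,\eta)\in\R^{n+1}\times\R^I$, let $\sigma\in\{\pm1\}^{n+1}$ be the sign vector of $\xi$, with the sign of $0$ taken to be $1$. Define
\begin{equation}\label{eq:defs}
\tau_r=\sum_{\iota\in I_r}|\eta_\iota|,\qquad S=\|\eta\|_1=\|\tau\|_1,\qquad
G=\|\xi\|_1+\|\eta\|_1-\|(\xi,\eta)\|_{P_\Gamma}.
\end{equation}
By Lemma~\ref{lem:gauge}, the volume of $P_\Gamma$ is governed by $G$.

\begin{lemma}\label{lem:norm}
For all $(\xi,\eta)$ we have $0\le G\le\eps\opt(\tau,\sigma)\le\eps S$. If $\min_i|\xi_i|\ge\eps S$, then $G=\eps\opt(\tau,\sigma)$.
\end{lemma}

\begin{proof}
By \eqref{eq:polar}, the polar of $P_\Gamma$ consists of the pairs $(\zeta,\omega)$ in the cube $[-1,1]^{d_0}$ such that
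\[
\eps\,a\cdot\zeta+\tfrac14\bigl(|\omega_{\iota_1}|+\dots+|\omega_{\iota_4}|\bigr)\le1-\eps c
\]
for every constraint and every choice of copies. These conditions do not involve the signs of the $\omega_\iota$. Hence $\|(\xi,\eta)\|_{P_\Gamma}$ is the maximum of $\xi\cdot\zeta+\sum_\iota|\eta_\iota||\omega_\iota|$ over the polar. Substitute $|\omega_\iota|=1-\eps u_\iota$. The objective becomes $\xi\cdot\zeta+S-\eps\sum_\iota|\eta_\iota|u_\iota$, and the conditions become $\zeta\in[-1,1]^{n+1}$ and
\begin{equation}\label{eq:copies}
0\le u_\iota\le1/\eps,\qquad\tfrac14(u_{\iota_1}+\dots+u_{\iota_4})\ge c+a\cdot\zeta .
\end{equation}

We claim that for fixed $\zeta$ the minimum of $\sum_\iota|\eta_\iota|u_\iota$ subject to \eqref{eq:copies} equals $\opt(\tau,\zeta)$. Given a solution of \eqref{eq:copies}, put $u_r=\min_{\iota\in I_r}u_\iota$. This vector satisfies \eqref{eq:form}, because \eqref{eq:copies} holds for the minimizing copies, and $\sum_r\tau_ru_r\le\sum_\iota|\eta_\iota|u_\iota$. Conversely, take an optimizer in $[0,4]^U$ of the covering program, and give every copy of $r$ the value $u_r$. Since $4\le1/\eps$, this satisfies \eqref{eq:copies}, and it has the same cost. The claim follows.

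For $|\zeta_i|\le1$ we have $|\xi_i|-\xi_i\zeta_i=|\xi_i|\,|\sigma_i-\zeta_i|$. Therefore
\begin{equation}\label{eq:G}
G=\min_{\zeta\in[-1,1]^{n+1}}\Bigl(\sum_{i=0}^n|\xi_i|\,|\sigma_i-\zeta_i|+\eps\opt(\tau,\zeta)\Bigr).
\end{equation}
Both terms are nonnegative. Taking $\zeta=\sigma$ and using Lemma~\ref{lem:stable}(1) gives the first assertion.

Suppose now that $\min_i|\xi_i|\ge\eps S$. Then the first term in \eqref{eq:G} is at least $\eps S\|\sigma-\zeta\|_\infty$. By Lemma~\ref{lem:stable}(3), the second is at least $\eps\opt(\tau,\sigma)-\eps S\|\sigma-\zeta\|_\infty$. So $\zeta=\sigma$ is a minimizer.
\end{proof}

\begin{proposition}\label{prop:volume}
Let $\mu$ be the average of $\val_\Gamma(x)$ over $x\in\{0,1\}^n$. Then
\[
\bigl|\nu(P_\Gamma)-1-\kappa(N+\mu)\bigr|\le\kappa/50 .
\]
\end{proposition}

\begin{proof}
Let the coordinates of $(\xi,\eta)$ be independent with density $\frac12e^{-|y|}$. By Lemma~\ref{lem:gauge}, $\nu(P_\Gamma)=\E e^G$. The vector $\sigma$ is uniform. The variables $\tau_r$ and $S$ are sums of $Lb_r$ and $M$ independent standard exponentials, respectively. We make three approximations, using the moment bounds of Lemma~\ref{lem:gamma}.

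First, we linearize the exponential. Since $0\le G\le\eps S$ and $\eps M=\kappa W\le1/2$,
\begin{equation}\label{eq:e1}
0\le\E e^G-1-\E G\le\sum_{j\ge2}\frac{\eps^j\,\E S^j}{j!}\le\sum_{j\ge2}(\eps M)^j\le2\kappa^2W^2 .
\end{equation}

Second, we replace $G$ by the optimum. The variable $S$ is independent of $\xi$, and $\Pr[|\xi_i|<y]\le y$ for $y\ge0$. So, given $S$, the event $\min_i|\xi_i|<\eps S$ has probability at most $(n+1)\eps S$. By Lemma~\ref{lem:norm},
\begin{equation}\label{eq:e2}
0\le\eps\,\E\opt(\tau,\sigma)-\E G\le(n+1)\eps^2\,\E S^2\le2(n+1)\kappa^2W^2 .
\end{equation}

Third, we replace the random costs $\tau$ by their mean $Lb$. By Lemma~\ref{lem:stable}(2),
\begin{equation}\label{eq:e3}
\eps\,\bigl|\E\opt(\tau,\sigma)-\E\opt(Lb,\sigma)\bigr|\le4\eps\sum_{r\in U}\sqrt{Lb_r}\le4\eps W\sqrt L=\frac\kappa{100}.
\end{equation}

By homogeneity and Lemma~\ref{lem:value}, $\eps\,\E\opt(Lb,\sigma)=\kappa(N+\mu)$. The bounds in \eqref{eq:e1} and \eqref{eq:e2} add up to $2(n+2)\kappa^2W^2=\kappa/100$. Together with \eqref{eq:e3}, this proves the proposition.
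\end{proof}

\section{Main result and its consequences}\label{sec:main}
We now combine the two preceding sections and amplify the gap.

\begin{theorem}\label{thm:main}
Given a circuit $C$ of size $s$ and depth $\Delta$, one can compute a positive integer
\[
\Lambda\le(\Delta\log s)^{O(\log s/\log\log s)}
\]
in deterministic time $\poly(\Lambda)$, with the following property. For every integer $k\ge1$ one can compute, in deterministic time $\poly(k\Lambda)$, a rational $V>0$ and a list of points in $\Q^d$, where $k\le d\le k\Lambda$, whose convex hull $P$ satisfies
\begin{align*}
\acc(C)\ge2/3\quad&\Longrightarrow\quad\vol(P)\ge e^{d/\Lambda}\,V,\\
\acc(C)\le1/3\quad&\Longrightarrow\quad\vol(P)\le e^{-d/\Lambda}\,V.
\end{align*}
Each point has at most six nonzero coordinates, $P=-P$, and $B_d\subseteq P\subseteq1.01\,B_d$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the game of Proposition~\ref{prop:game}, and keep the notation of Section~\ref{sec:polytope}. Put
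\[
\Lambda=\frac{48d_0}\kappa,\qquad P=P_\Gamma^{\oplus k},\qquad d=kd_0,\qquad
\nu_0=1+\kappa\Bigl(N+\frac{11}{20}\Bigr),\qquad V=\frac{2^d}{d!}\,\nu_0^k .
\]
Since $n\le s\le N$, we have $N\le\Lambda\le\poly(N)$. This gives the bounds on $\Lambda$, on $d$ and on the running time. Free sums preserve sparsity and symmetry, and $B_{d_0}^{\oplus k}=B_d$. So the last assertion follows from \eqref{eq:sandwich} and the remarks before it.

By Proposition~\ref{prop:game}, $\acc(C)\le\mu\le\acc(C)+1/10$. Note that $\nu_0\le2$, and that
\[
\frac23-\frac1{50}\ge\frac{11}{20}+\frac1{12},\qquad
\frac13+\frac1{10}+\frac1{50}\le\frac{11}{20}-\frac1{12}.
\]
If $\acc(C)\ge2/3$, Proposition~\ref{prop:volume} therefore gives
\[
\nu(P_\Gamma)\ge\nu_0+\kappa/12\ge\nu_0(1+\kappa/24)\ge\nu_0e^{\kappa/48}.
\]
If $\acc(C)\le1/3$, it gives
\[
\nu(P_\Gamma)\le\nu_0-\kappa/12\le\nu_0(1-\kappa/24)\le\nu_0e^{-\kappa/48}.
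\]
By Lemma~\ref{lem:gauge}, $\vol(P)=(2^d/d!)\,\nu(P_\Gamma)^k$. Since $k\kappa/48=d/\Lambda$, the theorem follows.
\end{proof}

\subsection{Consequences for derandomization}
Any approximation of $\vol(P)$ within a factor smaller than $e^{d/\Lambda}$ decides the circuit acceptance problem for $C$: one compares it with $V$. We use this observation with two choices of $k$.

\begin{corollary}[\textbf{Completeness}]\label{cor:complete}
Fix $\delta\in(0,1)$. The problem $\GapVol_\delta$ is in $\prBPP$. Every problem in $\prBPP$ reduces to it by a deterministic many-one reduction running in time $\ell^{O(\log\ell/\log\log\ell)}$ on inputs of length $\ell$. Moreover, the following are equivalent.
\begin{enumerate}
\item Every problem in $\prBPP$ can be solved in deterministic quasi-polynomial time.
\item The volume of the convex hull of given points can be approximated within a factor $1+\eps$ in deterministic time quasi-polynomial in the input length and $1/\eps$.
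\item The volume of the convex hull of given points in $\Q^d$ can be approximated within a factor $\exp(d^{1-\delta})$ in deterministic quasi-polynomial time.
\end{enumerate}
\end{corollary}

\begin{proof}
Membership in $\prBPP$ follows from Theorem~\ref{thm:dfk}. For hardness, apply Theorem~\ref{thm:main} with $k=(2\Lambda)^{\lceil1/\delta\rceil}$. Then $d^\delta\ge2\Lambda$, so $d/\Lambda\ge2d^{1-\delta}$. Since $\Delta\le s$, the reduction takes time $s^{O(\log s/\log\log s)}$. Quasi-polynomial bounds are closed under composition, so this also shows that (3) implies (1). Clearly (2) implies (3).

Assume (1). We may take $1/\eps$ to be an integer, given in unary. By Theorem~\ref{thm:dfk}, distinguishing $\vol(P)\ge(1+\eps)V$ (``yes'') from $\vol(P)\le V$ (``no'') is in $\prBPP$. It therefore has a deterministic quasi-polynomial-time algorithm. If the points do not affinely span $\R^d$, the volume is zero. Otherwise it lies between $2^{-\poly(\ell)}$ and $2^{\poly(\ell)}$. Run the algorithm on $V_j=(1+\eps)^j$ for $\poly(\ell/\eps)$ consecutive integers $j$, chosen so that the first answer must be ``yes'' and the last ``no''. If the first ``no'' occurs at $j$, then $V_{j-1}<\vol(P)<(1+\eps)V_j$. Outputting $V_j$ proves (2).
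\end{proof}

\begin{corollary}[\textbf{Polynomial time}]\label{cor:poly}
Suppose that for some $\delta\in(0,1)$ the volume of the convex hull of given points in $\Q^d$ can be approximated within a factor $\exp(d^{1-\delta})$ in deterministic polynomial time. Then the following problems can be solved in deterministic polynomial time.
\begin{enumerate}
\item For each fixed $j$, the circuit acceptance problem for circuits of depth at most $(\log s)^j$.
\item Edmonds' problem~\cite{Edm67}: given square integer matrices $A_1,\dots,A_m$ of the same order, decide whether $\det(\sum_iy_iA_i)$ is the zero polynomial.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $(\log s)^{\log s/\log\log s}=s$. So $\Lambda=s^{O(j+1)}$ when $\Delta\le(\log s)^j$, and the reduction in the preceding proof runs in polynomial time. This gives (1).

For (2), let $t$ be the order of the matrices, and choose each $y_i$ to be a uniform integer with $\lceil\log(3t)\rceil$ bits. By the Schwartz--Zippel lemma, a nonzero determinant polynomial takes a nonzero value with probability at least $2/3$. Integer determinants have efficiently constructible circuits of polynomial size and polylogarithmic depth~\cite{Ber84}. So (1) applies.
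\end{proof}

\begin{corollary}[\textbf{Circuit lower bounds}]\label{cor:lower}
Suppose that for $d\ge4$ the volume of the convex hull of given points in $\Q^d$ can be approximated within a factor $\exp(d/2^{(\log\log d)^2})$ in deterministic quasi-polynomial time. Then $\NEXP\not\subseteq\Ppoly$.
\end{corollary}

\begin{proof}
Let $j$ be the least positive integer with $2^{j^2}>\Lambda$, and apply Theorem~\ref{thm:main} with $k=2^{2^j}$. Since $d\ge k$, we have $2^{(\log\log d)^2}>\Lambda$. So the assumed algorithm decides the circuit acceptance problem for $C$.

As $\log\Lambda=O(\log^2s/\log\log s)$, we have $j=o(\log s)$, and hence $\log(k\Lambda)=s^{o(1)}$. The total running time is quasi-polynomial in $k\Lambda$, so it is $2^{s^{o(1)}}$.

A language in $\mathsf{MA}$ can now be decided nondeterministically in time $O(2^\ell)$ on inputs of length $\ell$: guess Merlin's message, and solve the circuit acceptance problem for Arthur's test. If $\NEXP\subseteq\Ppoly$, Theorem~\ref{thm:ikw} gives $\NEXP\subseteq\mathsf{NTIME}(2^\ell)$. This contradicts the nondeterministic time hierarchy theorem.
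\end{proof}

\appendix
\section{Some standard computations}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:gauge}]
By Fubini's theorem,
\[
\int_{\R^d}e^{-\|y\|_P}\,dy=\int_0^\infty e^{-t}\vol(tP)\,dt=d!\,\vol(P).
\]
Dividing by $2^d$ gives the first identity. The polar of $P^{\oplus k}$ is the product $(P^\circ)^k$. So the norm of $(y_1,\dots,y_k)$ with respect to $P^{\oplus k}$ is $\sum_j\|y_j\|_P$. The second identity now follows from the first by independence.
\end{proof}

\begin{lemma}\label{lem:gamma}
Let $S$ be a sum of $M\ge1$ independent standard exponential variables. Then $\E|S-M|\le\sqrt M$, and $\E S^j\le j!\,M^j$ for every integer $j\ge1$.
\end{lemma}

\begin{proof}
The mean and the variance of $S$ are both $M$, which gives the first bound. For the second, $\E S^j=\prod_{i=0}^{j-1}(M+i)$ and $M+i\le(i+1)M$.
\end{proof}

\end{document}
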